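\documentclass[12pt,reqno]{amsart}
\usepackage[a4paper,margin=2.4cm]{geometry}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\N}{{\mathbb N}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\nl}{\mathrm{nl}}
\newcommand{\lap}{\Delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\spw}[1]{^{\langle #1\rangle}}
\DeclareMathOperator{\sgn}{sgn}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

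\title[$L^p$-contractivity for powers of the Laplacian]
{The sharp range of $L^p$-contractivity for positive powers of the Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 47D06; Secondary 26D10, 35R11, 47B44}
\keywords{fractional heat semigroup, $L^p$-contractivity, Stroock--Varopoulos
inequality, ground state representation}

\begin{abstract}
For $0<\sigma\le1$, the semigroup $e^{-t(-\lap)^\sigma}$ has a positive kernel and is
a contraction on every $L^p(\R^n)$. For $\sigma>1$ positivity is lost, and Langer and
Maz'ya showed that for integer $\sigma\geq2$ contractivity holds only on $L^2$. We
determine the range for all $\sigma>0$ and all dimensions: the semigroup is a
contraction on $L^p(\R^n)$ if and only if
\[
 p=2\quad\text{or}\quad \min\{p,p'\}\geq2\sigma-1 .
\]
Thus a whole interval of exponents survives precisely when $\sigma<3/2$. Inside this
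interval we also prove the Stroock--Varopoulos inequality and the frequency-localised
Bernstein inequality. The proof uses a factorisation and a two-term
representation resembling those by which \v{S}tampach and Waclawek treated discrete Hardy inequalities
for $1<\sigma<3/2$. Here the representation is carried out on the range of a function
instead of its domain.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Introduction}

Let $\sigma>0$ and $1<p<\infty$. The fractional heat semigroup $e^{-t(-\lap)^\sigma}$
is a contraction on $L^p(\R^n)$ exactly when
\begin{equation}\label{eq:dissip}
 \cD_p[u]:=\int_{\R^n}|u|^{p-2}u\,(-\lap)^\sigma u\dd x\geq0
\end{equation}
for all real test functions $u$. For $p=2$ this is Plancherel's theorem. For
$0<\sigma\le1$ it holds for every $p$, since the semigroup is Markovian, and it
improves to the inequality of Stroock~\cite{str_84} and Varopoulos~\cite{var_85},
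\begin{equation}\label{eq:SV}
 \cD_p[u]\geq c\,\bigl\|(-\lap)^{\sigma/2}\bigl(|u|^{p/2}\sgn u\bigr)\bigr\|_2^2 .
\end{equation}
These two inequalities are the basis of $L^p$ estimates for equations with transport
and fractional dissipation; see C\'ordoba and C\'ordoba~\cite{cor_04} and
Ju~\cite{ju_05}. So is the Bernstein inequality $\cD_p[u]\geq cN^{2\sigma}\|u\|_p^p$
for functions with frequencies of size $N$, proved for $\sigma=1$
in~\cite{pla_00,dan_01} and for $\sigma<1$ in~\cite{cmz_07,li_13}.

For $\sigma>1$ the heat kernel changes sign and these arguments break down. Langer
and Maz'ya~\cite{lan-maz_99} proved that differential operators of order higher than
two do not generate contraction semigroups on $L^p$ for $p\ne2$; see also the
monograph~\cite{cia-maz_14}. This rules out \eqref{eq:dissip} for $p\neq2$ and
$\sigma=2,3,\dots$, but says nothing about the other powers. Li and
Sire~\cite{li-sir_23} studied the Bernstein inequality for $\sigma>1$. They
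constructed counterexamples, and obtained positive results for frequency-localised
functions in a restricted range of parameters. To our knowledge, the set of pairs
$(\sigma,p)$ for which \eqref{eq:dissip} holds has not been determined, and no pair
with $\sigma>1$ and $p\neq2$ was known to belong to it. In this article we find this
set.

Our proof has parallels in a recent paper of \v{S}tampach and Waclawek~\cite{sta-wac_26}
on a different question, that of optimal Hardy weights for powers of the discrete
Dirichlet Laplacian on the half-line. They meet the same obstacle: for
$1<\sigma<3/2$, the operator has off-diagonal entries of the wrong sign. They
overcome it by writing the operator as $\nabla^*(-\lap_{\mathrm N})^{\sigma-1}\nabla$,
where the middle factor is Markovian. This leads to a ground state representation, in
the spirit of Frank and Seiringer~\cite{fra-sei_08}, with one non-local and one local
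remainder. Both are non-negative when the gradient of the ground state is positive
and superharmonic for the middle factor, and a Riesz potential provides such a ground
state.

We use the analogous factorisation on the line. Inequality~\eqref{eq:dissip} is not quadratic
and has no distinguished ground state in the variable $x$. After factorising, we
therefore pass to the level sets of $u$, and let the nonlinearity
$F(t)=|t|^{p-2}t$ play the part of the ground state. The outcome is again an identity
with a non-local and a local remainder, both non-negative; see
Proposition~\ref{prop:two-term}. For $1<\sigma<3/2$ and smooth increasing $F$, it
yields
\begin{equation}\label{eq:intro-chain}
 \int_{\R^n}F(u)\,(-\lap)^\sigma u\dd x\geq\frac1{2\sigma-1}
 \int_{\R^n}\bigl((-\lap_{\R})^{\sigma-1}F'\bigr)(u)\,|\nabla u|^{2\sigma}\dd x,
\end{equation}
where $(-\lap_\R)^{\sigma-1}$ acts in the one-dimensional variable $t$. For $p<2$, the
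function $|t|^{p-2}$ is a Riesz potential, and it is superharmonic for
$(-\lap_\R)^{\sigma-1}$ precisely when $p\geq2\sigma-1$. This condition turns out to
be sharp.

Some other ingredients have earlier counterparts. Decompositions of non-local
energies into interactions of level sets go back to the generalised coarea formula of
Visintin~\cite{vis_91}. Estimates for such interactions, related to our
Lemma~\ref{lem:crossings}, occur in the work of Nguyen~\cite{ngu_06} and of
Antonucci, Gobbino, Migliorini and Picenni~\cite{agmp_20} on non-local approximations
of Sobolev norms. We reduce to one dimension by averaging over lines, as Loss and
Sloane did in~\cite{los-slo_10}. The value $\sigma=3/2$ is also the threshold for the
boundedness of $u\mapsto|u|$ on $H^\sigma$, by Bourdaud and Meyer~\cite{bou-mey_91}
and Oswald~\cite{osw_92}. Musina and Nazarov~\cite{mus-naz_19} showed that for
$1<\sigma<3/2$ this map strictly increases the energy of every sign-changing
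function, so the usual truncation proofs of \eqref{eq:dissip} are not available.

\subsection{Main results}

We write $p'$ for the conjugate exponent of $p$, and $H^{2\sigma,p}(\R^n)$ for the
Bessel potential space. Functions are real-valued unless stated otherwise. The first
theorem gives the contractivity range.

\begin{theorem}\label{thm:main}
Let $n\in\N$, $\sigma>0$, and $1\le p\le\infty$. The following are equivalent.
\begin{enumerate}[label=\normalfont(\roman*),itemsep=2pt]
\item $e^{-t(-\lap)^\sigma}$ is a contraction on $L^p(\R^n)$ for one, and then for
every, $t>0$.
\item Either $p=2$ or $\min\{p,p'\}\geq2\sigma-1$.
\end{enumerate}
For $1<p<\infty$, they are also equivalent to
\begin{enumerate}[label=\normalfont(\roman*),start=3]
\item $\cD_p[u]\geq0$ for all $u\in H^{2\sigma,p}(\R^n)$.
\end{enumerate}
\end{theorem}

\begin{remark}
Condition (ii) allows every $p$ if $\sigma\le1$, and only $p=2$ if $\sigma\geq3/2$.
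For $1<\sigma<3/2$ it reads
\[
 2\sigma-1\le p\le\frac{2\sigma-1}{2\sigma-2},
\]
in every dimension. For instance, $e^{-t(-\lap)^{5/4}}$ is a contraction on $L^p$
exactly for $3/2\le p\le3$. Theorem~\ref{thm:main} also holds for functions with
values in $\R^m$, and so for complex functions, because $|u|^p$ is a constant
multiple of the average of $|e\cdot u|^p$ over unit vectors $e$.
\end{remark}

\begin{remark}
Unlike mere boundedness of the semigroup, contractivity is stable under drifts and
Dirichlet conditions. Suppose that (ii) holds and $1<p<\infty$. If $b$ is bounded and
divergence-free, then every solution $u\in C^1_tL^p\cap C_tH^{2\sigma,p}$ of
\[
 \partial_tu+b\cdot\nabla u+(-\lap)^\sigma u=0
\]
satisfies $\frac{\mathrm d}{\mathrm dt}\|u\|_p^p=-p\,\cD_p[u]\le0$, however large $b$
is. Next, let $\Omega\subset\R^n$ be any open set. By the Trotter formula, the
semigroup of $(-\lap)^\sigma+k\mathbf 1_{\R^n\setminus\Omega}$ is contractive on $L^p$
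for all $k\geq0$. Letting $k\to\infty$ and using monotone convergence of
forms~\cite{sim_78} and Fatou's lemma, we see that the same is true of the Dirichlet
realisation of $(-\lap)^\sigma$ whose form domain consists of the functions in
$H^\sigma(\R^n)$ vanishing almost everywhere outside $\Omega$.
\end{remark}

In the interior of the range, the dissipation is coercive. For $1<\sigma<3/2$ and
$2\sigma-1<p<2$, set
\begin{equation}\label{eq:gamma}
 \gamma_{\sigma,p}:=\frac{2^{2\sigma-1}}{2\sigma-1}\,
 \frac{\Gamma(\frac{p+1}2)\,\Gamma(\sigma-\frac p2)}
      {\Gamma(\frac{p+1}2-\sigma)\,\Gamma(1-\frac p2)}>0 .
\end{equation}

\begin{theorem}\label{thm:coercive}
Let $n\in\N$, $1<\sigma<3/2$, and $\min\{p,p'\}>2\sigma-1$.
\begin{enumerate}[label=\normalfont(\roman*),itemsep=2pt]
\item There is $c=c(\sigma,p)>0$ such that the Stroock--Varopoulos
inequality~\eqref{eq:SV} holds for all $u\in H^{2\sigma,p}(\R^n)$.
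\item If $p<2$, then for all $u\in H^{2\sigma,p}(\R^n)$,
\[
 \cD_p[u]\geq\gamma_{\sigma,p}\int_{\{u\neq0\}}|u|^{p-2\sigma}|\nabla u|^{2\sigma}\dd x .
\]
\item There is $c=c(n,\sigma,p)>0$ such that
\[
 \cD_p[u]\geq cN^{2\sigma}\|u\|_p^p
\]
for all $N>0$ and all Schwartz functions $u$ with $\hat u(\xi)=0$ for $|\xi|<N$.
\end{enumerate}
\end{theorem}

\begin{remark}
Claim (i) fails at $p=2\sigma-1$. Indeed, if $u\in C_c^\infty(\R)$ and $u(x)=x$ near
the origin, then $\cD_p[u]$ is finite, whereas
$|u|^{\sigma-1/2}\sgn u\notin H^\sigma(\R)$.
\end{remark}

\subsection{Organisation}

The tools are developed in Section~\ref{sec:pre}, the central one being the two-term
representation of Proposition~\ref{prop:two-term}. Theorem~\ref{thm:main} is proved
in Section~\ref{sec:first} and Theorem~\ref{thm:coercive} in
Section~\ref{sec:second}.

\section{Preliminaries}\label{sec:pre}

\subsection{Notation}

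For $t\in\R$ and $r>0$, we put $t\spw{r}:=|t|^r\sgn t$ and
$\langle t\rangle:=1+|t|$. Differences are denoted by $\delta_hf(x):=f(x+h)-f(x)$. The
relation $A\asymp B$ means that $A/B$ lies between two positive constants. The Fourier
transform is unitary, $(-\lap)^\sigma$ is the multiplier $|\xi|^{2\sigma}$, and
\[
 \cQ(f,g):=\int_{\R^n}|\xi|^{2\sigma}\hat f\,\overline{\hat g}\dd\xi,
 \qquad \cQ[f]:=\cQ(f,f).
\]
For $f\in L^2$ we allow $\cQ[f]=+\infty$. By Fatou's lemma, $\cQ[\,\cdot\,]$ is lower
semicontinuous on $L^2$.

\subsection{The fractional heat semigroup}\label{subsec:semigroup}

We use the following standard facts, valid for all $\sigma>0$. The operator
$e^{-t(-\lap)^\sigma}$ is the convolution with $t^{-n/(2\sigma)}K_n(t^{-1/(2\sigma)}x)$,
where $K_n\in L^1(\R^n)$ is real, even, and has integral one. If $\sigma\le1$, then
$K_n\geq0$. For $1<p<\infty$, these operators form a strongly continuous semigroup on
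$L^p$. Its generator is $-(-\lap)^\sigma$ with domain $H^{2\sigma,p}$, in which
$C_c^\infty$ is dense. Finally, for a Schwartz function $\varphi$ on $\R$,
\begin{equation}\label{eq:decay}
 |(-\lap)^\sigma\varphi(x)|\le C_\varphi\langle x\rangle^{-1-2\sigma},
\end{equation}
where $C_\varphi$ is bounded by a Schwartz seminorm of $\varphi$.

By scaling, the norm $M_n(p)$ of $e^{-t(-\lap)^\sigma}$ on $L^p(\R^n)$ does not
depend on $t>0$. Since $K_n$ is even, $M_n(p)=M_n(p')$.

\begin{lemma}\label{lem:basic}
Let $\sigma>0$ and $1<p<\infty$.
\begin{enumerate}[label=\normalfont(\roman*),itemsep=2pt]
\item $M_n(p)\le1$ if and only if $\cD_p\geq0$ on $H^{2\sigma,p}(\R^n)$, and this
holds if and only if $\cD_p\geq0$ on $C_c^\infty(\R^n)$.
\item $M_1(p)\le M_n(p)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Claim (i): The map $u\mapsto u\spw{p-1}$ is continuous from $L^p$ to $L^{p'}$. Hence
$\cD_p$ is continuous on $H^{2\sigma,p}$, which gives the second equivalence. For
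$u\in H^{2\sigma,p}$ and $u(t):=e^{-t(-\lap)^\sigma}u$, we have
\[
 \frac{\mathrm d}{\mathrm dt}\|u(t)\|_p^p=-p\,\cD_p[u(t)],\qquad t\geq0 .
\]
Evaluating at $t=0$ and integrating in $t$ give the two directions of the first
equivalence.

Claim (ii): Let $n\geq2$, $f\in C_c^\infty(\R)$, $0\neq\chi\in C_c^\infty(\R^{n-1})$,
and $u_R(x):=f(x_1)\chi(x'/R)$. Since $\int K_n(y_1,y')\dd y'=K_1(y_1)$, dominated
convergence shows that
\[
 (K_n*u_R)(x_1,Rz)=\int_{\R^n}K_n(y)f(x_1-y_1)\chi(z-y'/R)\dd y
 \longrightarrow(K_1*f)(x_1)\chi(z)
\]
as $R\to\infty$. By Fatou's lemma,
$\|K_1*f\|_p\|\chi\|_p\le M_n(p)\|f\|_p\|\chi\|_p$.
\end{proof}

For the rest of this section we assume that $1<\sigma<3/2$ and put
\[
 s:=\sigma-1\in(0,1/2),\qquad
 C_s:=\Bigl(\int_\R\frac{1-\cos t}{|t|^{1+2s}}\dd t\Bigr)^{-1}.
\]
For a bounded Lipschitz function $g$ on $\R$, the integral
\begin{equation}\label{eq:singular}
 (-\lap_\R)^sg(t):=C_s\int_\R\frac{g(t)-g(a)}{|t-a|^{1+2s}}\dd a
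\end{equation}
converges absolutely. If $g$ is the inverse Fourier transform of a function $\hat g$
with $\langle\xi\rangle\hat g\in L^1$, then by Fubini's theorem \eqref{eq:singular}
agrees with the multiplier $|\xi|^{2s}$.

On the line we have the factorisation
$(-\lap)^\sigma=\partial^*(-\lap)^s\partial$. We use it in the following form.

\begin{lemma}\label{lem:factorisation}
For $f,g\in C_c^\infty(\R)$,
\[
 \cQ(f,g)=2\sigma(2\sigma-1)C_s\int_0^\infty
 \Bigl(\int_\R\bigl(h^2f'g'-\delta_hf\,\delta_hg\bigr)\dd x\Bigr)
 \frac{\mathrm dh}{h^{1+2\sigma}} .
\]
\end{lemma}

\begin{proof}
Let $P(h)$ be the inner integral. Then $P(0)=P'(0)=0$, and an integration by parts in
$x$ gives $P''(h)=\int\delta_hf'\,\delta_hg'\dd x$. By the factorisation and
\eqref{eq:singular},
\[
 \cQ(f,g)=\int_\R g'\,(-\lap_\R)^sf'\dd x=C_s\int_0^\infty P''(h)\,h^{1-2\sigma}\dd h .
\]
Now integrate by parts twice. There are no boundary terms, because
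$|P''(h)|\le C\min\{h^2,1\}$.
\end{proof}

\subsection{A two-term representation}

Fix $u\in C_c^\infty(\R)$ and two levels $a<b$. A \emph{crossing} is a bounded
connected component $(x_1,x_2)$ of $\{a<u<b\}$ with $\{u(x_1),u(x_2)\}=\{a,b\}$.
Crossings are disjoint, have length at least $(b-a)/\|u'\|_\infty$, and lie in the
convex hull of the support of $u$. So there are finitely many of them. Let
\[
 E_u(a,b):=\bigl\{(x,y)\in\R^2\bigm| x<y,\ \min\{u(x),u(y)\}<a,\
 \max\{u(x),u(y)\}>b\bigr\}.
\]
We compare the three quantities
\begin{align*}
 I_u(a,b)&:=2\sigma(2\sigma-1)\iint_{E_u(a,b)}\frac{\mathrm dx\dd y}{(y-x)^{1+2\sigma}},\\
 S_u(a,b)&:=\sum_{J\text{ crossing}}|J|^{1-2\sigma},\\
 L_u(a,b)&:=\frac1{(b-a)^{2\sigma}}\int_{\{a<u<b\}}|u'|^{2\sigma}\dd x .
\end{align*}
The function $S_u$ is continuous at $(a,b)$ whenever $a$ and $b$ are regular values
of $u$. By Sard's theorem, it is therefore measurable.

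\begin{lemma}\label{lem:crossings}
For all $a<b$, we have $I_u(a,b)\le S_u(a,b)\le L_u(a,b)$.
\end{lemma}

\begin{proof}
Let $(x,y)\in E_u(a,b)$, and suppose that $u(x)<a$ and $u(y)>b$; the other case is
symmetric. Let $x_2$ be the first point after $x$ at which $u=b$, and let $x_1$ be the
last point before $x_2$ at which $u=a$. Then $(x_1,x_2)$ is a crossing and
$x<x_1<x_2<y$. Thus $E_u(a,b)$ is covered by the quadrants
$(-\infty,x_1)\times(x_2,\infty)$ attached to the crossings. Since
\[
 2\sigma(2\sigma-1)\int_{-\infty}^{x_1}\int_{x_2}^\infty
 \frac{\mathrm dy\dd x}{(y-x)^{1+2\sigma}}=(x_2-x_1)^{1-2\sigma},
\]
the first inequality follows. On a crossing $J$, H\"older's inequality gives
\[
 (b-a)^{2\sigma}=\Bigl|\int_Ju'\dd x\Bigr|^{2\sigma}
 \le|J|^{2\sigma-1}\int_J|u'|^{2\sigma}\dd x .
\]
Summing over the crossings, we get the second inequality.
\end{proof}

\begin{definition}
A function $F\in C^\infty(\R)$ is \emph{admissible} if $F(0)=0$, $F'\geq0$, and both
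$F'$ and $F''$ are bounded.
\end{definition}

To two admissible functions $F$ and $G$ we associate the kernel
\[
 k(a,b):=F'(a)G'(b)+F'(b)G'(a),
\]
which is non-negative, bounded, and Lipschitz, and the potential
\begin{equation}\label{eq:V}
 V_k(t):=C_s\iint_{a<t<b}\frac{k(t,t)-k(a,b)}{(b-a)^{2\sigma}}\dd a\dd b .
\end{equation}
For $\psi\geq0$ we have
\begin{equation}\label{eq:triangle}
 \iint_{a<t<b}\psi(b-a)\dd a\dd b=\int_0^\infty r\,\psi(r)\dd r .
\end{equation}
The numerator in \eqref{eq:V} is at most $C\min\{1,b-a\}$ in absolute value, and
$\min\{1,r\}\,r^{1-2\sigma}$ is integrable on $(0,\infty)$ because $1<\sigma<3/2$.
Hence \eqref{eq:V} converges absolutely, uniformly in $t$.

The next identity is our counterpart of the two-term ground state representation
of~\cite{sta-wac_26}.

\begin{proposition}\label{prop:two-term}
Let $1<\sigma<3/2$, let $F$ and $G$ be admissible, and let $u\in C_c^\infty(\R)$. Then
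\[
 \cQ(F(u),G(u))-\int_\R V_k(u)\,|u'|^{2\sigma}\dd x=R_{\nl}[k,u]+R_{\loc}[k,u],
\]
where the remainders
\[
 R_{\nl}[k,u]:=C_s\iint_{a<b}k\,(S_u-I_u)\dd a\dd b,\qquad
 R_{\loc}[k,u]:=C_s\iint_{a<b}k\,(L_u-S_u)\dd a\dd b
\]
are finite and have non-negative integrands.
\end{proposition}

\begin{proof}
\emph{Step 1: A cut-off in the range of $u$.}
For $\eps\geq0$, $x\in\R$, and $h>0$, let $\Phi_\eps(x,h)$ be the integral of $k$ over
the triangle
\[
 \bigl\{(a,b)\bigm| b-a>\eps,\text{ and $a,b$ lie strictly between $u(x)$ and
 $u(x+h)$}\bigr\},
\]
whose area is $\frac12(|\delta_hu(x)|-\eps)_+^2$. Put also
\[
 T_\eps(x,h):=\tfrac12\,k(u(x),u(x))\,\bigl(h|u'(x)|-\eps\bigr)_+^2 .
\]
With $f:=F(u)$ and $g:=G(u)$, both in $C_c^\infty(\R)$, we have
$\Phi_0=\delta_hf\,\delta_hg$ and $T_0=h^2f'g'$.

In this proof, $C$ may depend on $u$ and $k$, but not on $\eps$, $x$, or $h$. Since
$k$ is Lipschitz,
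\[
 \bigl|\Phi_\eps-\tfrac12\,k(u(x),u(x))\,(|\delta_hu|-\eps)_+^2\bigr|
 \le C|\delta_hu|^3\le Ch^3 .
\]
Moreover,
\[
 \bigl|(|\delta_hu|-\eps)_+^2-(h|u'|-\eps)_+^2\bigr|
 \le\bigl(|\delta_hu|+h|u'|\bigr)\,|\delta_hu-hu'|\le Ch^3 .
\]
So for $h\le1$ we have $|T_\eps-\Phi_\eps|\le Ch^3$, and both functions vanish unless
$x$ is within distance one of the support of $u$. For $h>1$,
\[
 |T_\eps-\Phi_\eps|\le C\bigl(h^2u'(x)^2+u(x)^2+u(x+h)^2\bigr).
\]
These bounds are integrable with respect to $h^{-1-2\sigma}\dd h\dd x$, the first
because $\sigma<3/2$ and the second because $\sigma>1$.
Lemma~\ref{lem:factorisation} and dominated convergence now give
\begin{equation}\label{eq:step1}
 \cQ(f,g)=C_s\lim_{\eps\to0_+}2\sigma(2\sigma-1)
 \int_\R\int_0^\infty(T_\eps-\Phi_\eps)\,\frac{\mathrm dh\dd x}{h^{1+2\sigma}} .
\end{equation}

\emph{Step 2: Evaluation for fixed $\eps>0$.}
Write $\Lambda_\eps(t):=\{(a,b)\mid a<t<b,\ b-a>\eps\}$. For $m\geq0$, a direct
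integration and \eqref{eq:triangle} show that
\[
 \sigma(2\sigma-1)\int_0^\infty(mh-\eps)_+^2\,\frac{\mathrm dh}{h^{1+2\sigma}}
 =m^{2\sigma}\,\frac{\eps^{2-2\sigma}}{2\sigma-2}
 =m^{2\sigma}\iint_{\Lambda_\eps(t)}\frac{\mathrm da\dd b}{(b-a)^{2\sigma}}
\]
for every $t\in\R$. Taking $m=|u'(x)|$ and $t=u(x)$, we obtain
\begin{equation}\label{eq:T}
 2\sigma(2\sigma-1)\int_\R\int_0^\infty T_\eps\,\frac{\mathrm dh\dd x}{h^{1+2\sigma}}
 =\int_\R|u'(x)|^{2\sigma}\iint_{\Lambda_\eps(u(x))}
 \frac{k(u(x),u(x))}{(b-a)^{2\sigma}}\dd a\dd b\dd x .
\end{equation}
By Tonelli's theorem, we also have
\begin{align}
 2\sigma(2\sigma-1)\int_\R\int_0^\infty\Phi_\eps\,\frac{\mathrm dh\dd x}{h^{1+2\sigma}}
 &=\iint_{b-a>\eps}k\,I_u\dd a\dd b,\label{eq:Phi}\\
 \int_\R|u'(x)|^{2\sigma}\iint_{\Lambda_\eps(u(x))}
 \frac{k(a,b)}{(b-a)^{2\sigma}}\dd a\dd b\dd x
 &=\iint_{b-a>\eps}k\,L_u\dd a\dd b .\label{eq:L}
\end{align}
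The integrals \eqref{eq:T} and \eqref{eq:L} are finite because $k$ is bounded, and
\eqref{eq:Phi} is finite because $I_u\le L_u$. Consequently, the expression under the
limit in \eqref{eq:step1} equals
\[
 \int_\R|u'(x)|^{2\sigma}\iint_{\Lambda_\eps(u(x))}
 \frac{k(u(x),u(x))-k(a,b)}{(b-a)^{2\sigma}}\dd a\dd b\dd x
 +\iint_{b-a>\eps}k\,(L_u-I_u)\dd a\dd b .
\]

\emph{Step 3: Removal of the cut-off.}
As $\eps\to0_+$, the first term tends to $C_s^{-1}\int V_k(u)|u'|^{2\sigma}\dd x$ by
dominated convergence. In the second, $L_u-I_u=(L_u-S_u)+(S_u-I_u)$ is a sum of two
non-negative functions by Lemma~\ref{lem:crossings}, so monotone convergence applies.
Its limit is finite by \eqref{eq:step1}.
\end{proof}

We draw two consequences, which hold in every dimension. For admissible $G$, let
\[
 W_G(t):=C_s\int_\R\frac{(G'(t)-G'(a))^2}{|t-a|^{1+2s}}\dd a .
\]

\begin{proposition}\label{prop:chain}
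Let $1<\sigma<3/2$, let $F$ be admissible, and let $u\in C_c^\infty(\R^n)$. Then
\eqref{eq:intro-chain} holds, that is,
\begin{equation}\label{eq:chain}
 \cQ(u,F(u))\geq\frac1{2\sigma-1}\int_{\R^n}
 \bigl((-\lap_\R)^sF'\bigr)(u)\,|\nabla u|^{2\sigma}\dd x .
\end{equation}
If $G$ is admissible and $(G')^2=F'$, then also
\begin{equation}\label{eq:chain2}
 \cQ[G(u)]\le\cQ(u,F(u))+\frac2{2\sigma-1}\int_{\R^n}W_G(u)\,|\nabla u|^{2\sigma}\dd x .
\end{equation}
\end{proposition}

\begin{proof}
Let first $n=1$. For any $\phi$ for which the integrals converge absolutely,
integration in one of the two variables gives
\begin{equation}\label{eq:one-variable}
 \iint_{a<t<b}\frac{\phi(a)+\phi(b)}{(b-a)^{2\sigma}}\dd a\dd b
 =\frac1{2\sigma-1}\int_\R\frac{\phi(a)}{|t-a|^{1+2s}}\dd a .
\end{equation}
The pair formed by $F$ and the identity has the kernel $k_1(a,b)=F'(a)+F'(b)$. By
\eqref{eq:one-variable} with $\phi=F'(t)-F'$,
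\[
 V_{k_1}=\frac1{2\sigma-1}\,(-\lap_\R)^sF' .
\]
So \eqref{eq:chain} follows from Proposition~\ref{prop:two-term} by dropping the
remainders.

The pair $(G,G)$ has the kernel $k_2(a,b)=2G'(a)G'(b)$, and
\[
 k_1(a,b)-k_2(a,b)=(G'(a)-G'(b))^2\geq0 .
\]
Hence the remainders for $k_2$ do not exceed those for $k_1$. Since
$k_1(t,t)=k_2(t,t)$, formula \eqref{eq:one-variable} with $\phi=2(G'(t)-G')^2$ yields
\[
 V_{k_2}(t)-V_{k_1}(t)=C_s\iint_{a<t<b}\frac{(G'(a)-G'(b))^2}{(b-a)^{2\sigma}}\dd a\dd b
 \le\frac2{2\sigma-1}\,W_G(t).
\]
Subtracting the two instances of Proposition~\ref{prop:two-term} gives
\eqref{eq:chain2}.

Now let $n\geq2$. Let $\mu$ be the multiple of the surface measure on the unit sphere
for which $\int|\omega\cdot\xi|^{2\sigma}\dd\mu(\omega)=|\xi|^{2\sigma}$ for all
$\xi\in\R^n$. For $z\in\omega^\perp$, write $f_{\omega,z}(x):=f(z+x\omega)$, $x\in\R$.
Plancherel's theorem in $z$ gives
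\[
 \cQ(f,g)=\int\int_{\omega^\perp}\cQ(f_{\omega,z},g_{\omega,z})\dd z\dd\mu(\omega),
 \qquad f,g\in C_c^\infty(\R^n).
\]
For bounded measurable $V$, the choice of $\mu$ also gives
\[
 \int_{\R^n}V(u)\,|\nabla u|^{2\sigma}\dd x
 =\int\int_{\omega^\perp}\int_\R V(u_{\omega,z})\,|u_{\omega,z}'|^{2\sigma}
 \dd x\dd z\dd\mu(\omega).
\]
It remains to apply the one-dimensional inequalities to each $u_{\omega,z}$ and to
integrate.
\end{proof}

\subsection{A parameter function from the Riesz potential}\label{subsec:riesz}

For $0<\alpha<1/2$, the Riesz kernel on the line is
\[
 \cI_\alpha(t):=\frac{\Gamma(\frac12-\alpha)}{4^\alpha\sqrt\pi\,\Gamma(\alpha)}\,
 |t|^{2\alpha-1},
\]
and we let $\cI_0$ be the Dirac mass. On Schwartz functions, convolution with
$\cI_\alpha$ is the multiplier $|\xi|^{-2\alpha}$; see~\cite[Chapter~V, \S1]{ste_70}.
Therefore, for $\varphi\in C_c^\infty(\R)$,
\begin{equation}\label{eq:riesz}
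 (-\lap_\R)^s(\cI_\alpha*\varphi)=\cI_{\alpha-s}*\varphi,\qquad s\le\alpha<1/2 .
\end{equation}

Let $2\sigma-1\le p<2$. Fix an even function $0\le\rho\in C_c^\infty((-1,1))$ with
integral one, and put $\rho_\eps(t):=\eps^{-1}\rho(t/\eps)$. For $\eps>0$, define
\begin{equation}\label{eq:FG}
 F_0(t):=t\spw{p-1},\qquad F_\eps:=F_0*\rho_\eps,\qquad
 G_\eps(t):=\int_0^t\sqrt{F_\eps'(a)}\dd a .
\end{equation}

\begin{lemma}\label{lem:parameter}
Let $1<\sigma<3/2$ and $2\sigma-1\le p<2$.
\begin{enumerate}[label=\normalfont(\roman*),itemsep=2pt]
\item $F_\eps$ and $G_\eps$ are admissible, and $F_\eps$ is a diffeomorphism of $\R$.
\item As $\eps\to0_+$, we have, locally uniformly,
\[
 F_\eps\to F_0,\qquad F_\eps^{-1}\to F_0^{-1},\qquad
 G_\eps(t)\to\tfrac2p\sqrt{p-1}\;t\spw{p/2}.
\]
\item $(-\lap_\R)^sF_\eps'\geq0$. If $p>2\sigma-1$, then
\[
 (-\lap_\R)^sF_\eps'=(2\sigma-1)\,\gamma_{\sigma,p}\;|\cdot|^{p-2\sigma}*\rho_\eps .
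\]
\item If $p>2\sigma-1$, then $W_{G_\eps}\le A\,(-\lap_\R)^sF_\eps'$ for a constant
$A=A(\sigma,p)$ independent of $\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
Claim (i): Since $F_\eps(t)=\eps^{p-1}F_1(t/\eps)$, we may take $\eps=1$. The function
$F_1$ is smooth and odd, and $F_1'=(p-1)|\cdot|^{p-2}*\rho$ is strictly positive.
Differentiating under the convolution for $|t|\geq2$, we find
\begin{equation}\label{eq:F-bounds}
 F_1'(t)\asymp\langle t\rangle^{p-2},\qquad |F_1''(t)|\le C\langle t\rangle^{p-3}.
\end{equation}
Consequently,
\begin{equation}\label{eq:G-bounds}
 G_1'(t)\asymp\langle t\rangle^{p/2-1},\qquad |G_1''(t)|\le C\langle t\rangle^{p/2-2}.
\end{equation}
As $1<p<2$, the claim follows.

Claim (ii): The function $F_0$ is H\"older continuous, so
$\kappa_\eps:=\|F_\eps-F_0\|_\infty\to0$. By monotonicity,
$F_0^{-1}(t-\kappa_\eps)\le F_\eps^{-1}(t)\le F_0^{-1}(t+\kappa_\eps)$, which gives the
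second limit. Since $F_\eps'\to F_0'$ in $L^1_{\loc}$, the square roots converge in
$L^2_{\loc}$, and the third limit follows.

Claim (iii): Put $\alpha:=(p-1)/2$. The assumption $2\sigma-1\le p<2$ says exactly
that $s\le\alpha<1/2$. The function $F_\eps'$ is a positive multiple of
$\cI_\alpha*\rho_\eps$, so \eqref{eq:riesz} shows that $(-\lap_\R)^sF_\eps'\geq0$. If
$\alpha>s$, it shows that $(-\lap_\R)^sF_\eps'$ is $|\cdot|^{p-2\sigma}*\rho_\eps$
multiplied by
\[
 (p-1)\,4^s\,\frac{\Gamma(\alpha)\,\Gamma(\frac12-\alpha+s)}
 {\Gamma(\frac12-\alpha)\,\Gamma(\alpha-s)}=(2\sigma-1)\,\gamma_{\sigma,p}.
\]

Claim (iv): Both sides have the form $\eps^{p-2\sigma}\phi(t/\eps)$, so we may again
take $\eps=1$. Since $-1<p-2\sigma<0$, claim (iii) gives
$(-\lap_\R)^sF_1'(t)\asymp\langle t\rangle^{p-2\sigma}$. We split the integral defining
$W_{G_1}(t)$ into two parts. Where $|a-t|\le\langle t\rangle/2$, the second bound in
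\eqref{eq:G-bounds} gives the contribution
\[
 C\langle t\rangle^{p-4}\int_0^{\langle t\rangle}r^{1-2s}\dd r
 \le C\langle t\rangle^{p-2\sigma}.
\]
Elsewhere $\langle a\rangle+\langle t\rangle\le5|a-t|$, and the first bound in
\eqref{eq:G-bounds} gives the contribution
\[
 C\int_\R\frac{\langle a\rangle^{p-2}+\langle t\rangle^{p-2}}
 {(\langle a\rangle+\langle t\rangle)^{1+2s}}\dd a\le C\langle t\rangle^{p-2\sigma},
\]
because $-1<p-2<0$.
\end{proof}

\section{Proof of the first main result: Theorem~\ref{thm:main}}\label{sec:first}

The equivalence of (i) and (iii) is Lemma~\ref{lem:basic}(i). We show that (i) and
(ii) are equivalent.

\subsection{Contractivity}\label{subsec:contractivity}

Assume (ii). If $p=2$, contractivity follows from Plancherel's theorem, and if
$\sigma\le1$, it follows from $K_n\geq0$. In the remaining cases $1<\sigma<3/2$, and
since $M_n(p)=M_n(p')$, we may assume that $2\sigma-1\le p<2$.

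Let $u\in C_c^\infty(\R^n)$, and let $F_\eps$ be given by \eqref{eq:FG}. By
\eqref{eq:chain} and Lemma~\ref{lem:parameter}(i),(iii),
\[
 \int_{\R^n}F_\eps(u)\,(-\lap)^\sigma u\dd x=\cQ(u,F_\eps(u))\geq0 .
\]
The functions $F_\eps(u)$ are supported in the support of $u$ and converge uniformly
to $u\spw{p-1}$, and $(-\lap)^\sigma u$ is bounded. Hence
\begin{equation}\label{eq:limit}
 \cD_p[u]=\lim_{\eps\to0_+}\cQ(u,F_\eps(u))\geq0 .
\end{equation}
By Lemma~\ref{lem:basic}(i), $M_n(p)\le1$.

\subsection{Sharpness of the range}

Assume that (ii) fails, so that $\sigma>1$. We must show that $M_n(p)>1$. By duality,
we may suppose that $1\le p<\min\{2,2\sigma-1\}$. If $M_n(1)\le1$, then $M_n(q)\le1$
for all $q$ by Young's inequality, because $M_n(1)=\|K_n\|_1$. It therefore suffices to
treat
\begin{equation}\label{eq:bad-p}
 1<p<\min\{2,2\sigma-1\}.
\end{equation}
By Lemma~\ref{lem:basic}, it is enough to find $u\in C_c^\infty(\R)$ with
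$\cD_p[u]<0$. We perturb the function $x$, which $(-\lap)^\sigma$ formally
annihilates, and then cut it off far away. The same linear profile underlies
Dahlberg's degeneracy theorem for composition operators~\cite{dah_79}. Here $\sigma>1$
is arbitrary.

\emph{Step 1: The perturbation.}
By \eqref{eq:decay}, the functional
\[
 \ell(\varphi):=\int_\R x\spw{p-1}\,(-\lap)^\sigma\varphi\dd x
\]
is continuous on the Schwartz space. Suppose that it vanishes on $C_c^\infty(\R)$, and
hence identically. Every function whose Fourier transform is in
$C_c^\infty(\R\setminus\{0\})$ has the form $(-\lap)^\sigma\varphi$ with $\varphi$ a
complex Schwartz function. So the Fourier transform of $x\spw{p-1}$ is supported at the
origin, and $x\spw{p-1}$ is a polynomial. This is false, since $0<p-1<1$.

We can thus choose $\varphi\in C_c^\infty(\R)$ with $\ell(\varphi)<0$. By dominated
convergence, there is $\eps>0$ such that
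\[
 \theta:=\int_\R\bigl(x+\eps\varphi(x)\bigr)\spw{p-1}(-\lap)^\sigma\varphi(x)\dd x<0 .
\]

\emph{Step 2: The cut-off.}
Take $\eta\in C_c^\infty(\R)$ with $\eta(x)=x$ for $|x|\le1$, and put
\[
 u_R(x):=R\,\eta(x/R)+\eps\varphi(x),\qquad R\geq1 .
\]
Then $|u_R(x)|\le C\min\{\langle x\rangle,R\}$ with $C$ independent of $R$, and
$u_R(x)\to x+\eps\varphi(x)$ pointwise as $R\to\infty$. We have
\[
 \cD_p[u_R]=R^{1-2\sigma}\int_\R u_R\spw{p-1}\,\bigl((-\lap)^\sigma\eta\bigr)(x/R)\dd x
 +\eps\int_\R u_R\spw{p-1}\,(-\lap)^\sigma\varphi\dd x .
\]
The first term is bounded in absolute value by
$CR^{p+1-2\sigma}\|(-\lap)^\sigma\eta\|_1$, which tends to zero by \eqref{eq:bad-p}.
The second tends to $\eps\theta$ by \eqref{eq:decay} and dominated convergence. Hence
$\cD_p[u_R]<0$ for large $R$, and Theorem~\ref{thm:main} follows. \qed

\section{Proof of the second main result: Theorem~\ref{thm:coercive}}\label{sec:second}

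It suffices to prove claims (i) and (ii) for $u\in C_c^\infty(\R^n)$. Indeed, let
$u_j\to u$ in $H^{2\sigma,p}$. Then $\cD_p[u_j]\to\cD_p[u]$ and
$u_j\spw{p/2}\to u\spw{p/2}$ in $L^2$. Along a subsequence, $u_j\to u$ and
$\nabla u_j\to\nabla u$ almost everywhere. Both inequalities then pass to the limit by
Fatou's lemma. Claim (i) is trivial for $p=2$.

\subsection{Case \texorpdfstring{$p<2$}{p<2}}

By \eqref{eq:chain} and Lemma~\ref{lem:parameter}(iii),
\[
 \cQ(u,F_\eps(u))\geq\gamma_{\sigma,p}\int_{\R^n}
 \bigl(|\cdot|^{p-2\sigma}*\rho_\eps\bigr)(u)\,|\nabla u|^{2\sigma}\dd x .
\]
The convolution converges to $|t|^{p-2\sigma}$ at every $t\neq0$. So claim (ii) follows
from \eqref{eq:limit} and Fatou's lemma.

Next, we combine \eqref{eq:chain2}, Lemma~\ref{lem:parameter}(iv), and
\eqref{eq:chain}. This gives
\begin{equation}\label{eq:SV-eps}
 \cQ[G_\eps(w)]\le(1+2A)\,\cQ(w,F_\eps(w))\qquad\text{for all }w\in C_c^\infty(\R^n).
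\end{equation}
Take $w=u$ and let $\eps\to0_+$. By Lemma~\ref{lem:parameter}(ii),
$G_\eps(u)\to\frac2p\sqrt{p-1}\,u\spw{p/2}$ in $L^2$. Lower semicontinuity and
\eqref{eq:limit} yield
\begin{equation}\label{eq:SV-final}
 \frac4{pp'}\,\cQ\bigl[u\spw{p/2}\bigr]\le(1+2A)\,\cD_p[u],
\end{equation}
which is claim (i).

\subsection{Case \texorpdfstring{$p>2$}{p>2}}

Now $2\sigma-1<p'<2$. Let $F_\eps$, $G_\eps$, and $A$ be those of
Subsection~\ref{subsec:riesz} for the exponent $p'$, so that
$F_0^{-1}(t)=t\spw{p-1}$. By Lemma~\ref{lem:parameter}(i), the function
$w_\eps:=F_\eps^{-1}(u)$ belongs to $C_c^\infty(\R^n)$ and has the same support as $u$.
Applying \eqref{eq:SV-eps} to it, we get
\[
 \cQ[G_\eps(w_\eps)]\le(1+2A)\int_{\R^n}w_\eps\,(-\lap)^\sigma u\dd x .
\]
By Lemma~\ref{lem:parameter}(ii) and the identity $(p-1)p'=p$, we have, uniformly,
\[
 w_\eps\to u\spw{p-1}\quad\text{and}\quad
 G_\eps(w_\eps)\to\tfrac2{p'}\sqrt{p'-1}\;u\spw{p/2}.
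\]
In the limit we obtain \eqref{eq:SV-final} again. This completes the proof of
claim~(i).

\subsection{The Bernstein inequality}

By scaling, we may assume that $N=1$ and $u\neq0$. Put $v:=u\spw{p/2}$, so that
$\|v\|_2^2=\|u\|_p^p$. By claim (i), $v\in H^\sigma\subset H^1$, and
$\nabla v=\frac p2|u|^{p/2-1}\nabla u$ on $\{u\neq0\}$. We first check that
\begin{equation}\label{eq:first-order}
 \|v\|_2\le C\|\nabla v\|_2 .
\end{equation}
This is the known case $\sigma=1$ of the Bernstein
inequality~\cite{pla_00,dan_01}, and we recall the short argument. Since $\hat u$
vanishes on the unit ball, the field $U:=\nabla\lap^{-1}u$ is Schwartz, and Mikhlin's
theorem gives $\|U\|_p\le C\|u\|_p$ and $\|u\|_p\le C\|\nabla u\|_p$. If $p\geq2$,
then $u=\operatorname{div}U$ and H\"older's inequality yield
\[
 \|u\|_p^p=-(p-1)\int_{\R^n}|u|^{p-2}\,\nabla u\cdot U\dd x
 \le C\|\nabla v\|_2\,\|u\|_p^{p/2}.
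\]
If $p<2$, we use that $\nabla u=0$ almost everywhere on $\{u=0\}$, and obtain
\[
 \|u\|_p\le C\|\nabla u\|_p\le C\bigl\||u|^{1-p/2}\nabla v\bigr\|_p
 \le C\|\nabla v\|_2\,\|u\|_p^{1-p/2}.
\]
Either estimate gives \eqref{eq:first-order}.

Finally, H\"older's inequality on the Fourier side gives
$\|\nabla v\|_2^{2\sigma}\le\cQ[v]\,\|v\|_2^{2\sigma-2}$. Together with
\eqref{eq:first-order}, this shows that $\|u\|_p^p=\|v\|_2^2\le C\cQ[v]$. Claim (iii)
now follows from claim (i). \qed

\begin{thebibliography}{99}

\bibitem{agmp_20}
C.~Antonucci, M.~Gobbino, M.~Migliorini, and N.~Picenni,
Optimal constants for a nonlocal approximation of Sobolev norms and total variation,
\emph{Anal. PDE} 13 (2020), 595--625.

\bibitem{bou-mey_91}
G.~Bourdaud and Y.~Meyer,
Fonctions qui op\`erent sur les espaces de Sobolev,
\emph{J. Funct. Anal.} 97 (1991), 351--360.

\bibitem{cmz_07}
Q.~Chen, C.~Miao, and Z.~Zhang,
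A new Bernstein's inequality and the 2D dissipative quasi-geostrophic equation,
\emph{Comm. Math. Phys.} 271 (2007), 821--838.

\bibitem{cia-maz_14}
A.~Cialdea and V.~Maz'ya,
\emph{Semi-bounded Differential Operators, Contractive Semigroups and Beyond},
Birkh\"auser, 2014.

\bibitem{cor_04}
A.~C\'ordoba and D.~C\'ordoba,
A maximum principle applied to quasi-geostrophic equations,
\emph{Comm. Math. Phys.} 249 (2004), 511--528.

\bibitem{dah_79}
B.~E.~J.~Dahlberg,
A note on Sobolev spaces,
\emph{Proc. Sympos. Pure Math.} 35, Part 1 (1979), 183--185.

\bibitem{dan_01}
R.~Danchin,
Local theory in critical spaces for compressible viscous and heat-conductive gases,
\emph{Comm. Partial Differential Equations} 26 (2001), 1183--1233.

\bibitem{fra-sei_08}
R.~L.~Frank and R.~Seiringer,
Non-linear ground state representations and sharp Hardy inequalities,
\emph{J. Funct. Anal.} 255 (2008), 3407--3430.

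\bibitem{ju_05}
N.~Ju,
The maximum principle and the global attractor for the dissipative 2D
quasi-geostrophic equations,
\emph{Comm. Math. Phys.} 255 (2005), 161--181.

\bibitem{lan-maz_99}
M.~Langer and V.~Maz'ya,
On $L^p$-contractivity of semigroups generated by linear partial differential
operators,
\emph{J. Funct. Anal.} 164 (1999), 73--109.

\bibitem{li_13}
D.~Li,
On a frequency localized Bernstein inequality and some generalized Poincar\'e-type
inequalities,
\emph{Math. Res. Lett.} 20 (2013), 933--945.

\bibitem{li-sir_23}
D.~Li and Y.~Sire,
Remarks on the Bernstein inequality for higher order operators and related results,
\emph{Trans. Amer. Math. Soc.} 376 (2023).

\bibitem{los-slo_10}
M.~Loss and C.~Sloane,
Hardy inequalities for fractional integrals on general domains,
\emph{J. Funct. Anal.} 259 (2010), 1369--1379.

\bibitem{mus-naz_19}
R.~Musina and A.~I.~Nazarov,
A note on truncations in fractional Sobolev spaces,
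\emph{Bull. Math. Sci.} 9 (2019); arXiv:1701.04425.

\bibitem{ngu_06}
H.-M.~Nguyen,
Some new characterizations of Sobolev spaces,
\emph{J. Funct. Anal.} 237 (2006), 689--720.

\bibitem{osw_92}
P.~Oswald,
On the boundedness of the mapping $f\to|f|$ in Besov spaces,
\emph{Comment. Math. Univ. Carolin.} 33 (1992), 57--66.

\bibitem{pla_00}
F.~Planchon,
Sur une in\'egalit\'e de type Poincar\'e,
\emph{C. R. Acad. Sci. Paris S\'er. I Math.} 330 (2000), 21--23.

\bibitem{sim_78}
B.~Simon,
A canonical decomposition for quadratic forms with applications to monotone
convergence theorems,
\emph{J. Funct. Anal.} 28 (1978), 377--385.

\bibitem{sta-wac_26}
F.~\v{S}tampach and J.~Waclawek,
Optimal Hardy weights for the fractional discrete Dirichlet Laplacian on the
half-line, arXiv:2610.31171 (2026).

\bibitem{ste_70}
E.~M.~Stein,
\emph{Singular Integrals and Differentiability Properties of Functions},
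Princeton University Press, 1970.

\bibitem{str_84}
D.~W.~Stroock,
\emph{An Introduction to the Theory of Large Deviations},
Springer, 1984.

\bibitem{var_85}
N.~Th.~Varopoulos,
Hardy--Littlewood theory for semigroups,
\emph{J. Funct. Anal.} 63 (1985), 240--260.

\bibitem{vis_91}
A.~Visintin,
Generalized coarea formula and fractal sets,
\emph{Japan J. Indust. Appl. Math.} 8 (1991), 175--201.

\end{thebibliography}

\end{document}
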